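\documentclass[12pt]{article}
\usepackage{amsmath,amscd,amsthm,amssymb}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{proposition}[theorem]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{REMARK}
\newtheorem{remarks}[theorem]{REMARKS}

\def\rank{\operatorname{rank}}
\def\Ker{\operatorname{Ker}}
\def\Hom{\operatorname{Hom}}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\HH{\mathbb H}
\def\mm{\mathfrak m}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cK{\mathcal K}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\cZ{\mathcal Z}
\def\ext{{\textstyle\bigwedge}}
\let\phi=\varphi
\let\iso=\cong
\let\tilde=\widetilde

\begin{document}
\thispagestyle{empty}\vspace*{1in}
{\large\noindent\uppercase{Koszul bicomplexes and the toral rank
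conjecture in rank four}\par}
\vspace{2\baselineskip}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A finite free differential graded module over a polynomial ring,
with cohomology of finite dimension, determines two vector bundles
on projective space. By means of Koszul bicomplexes we exhibit
cohomology classes in the exterior powers of these bundles, and we
use the classes to bound their first Chern classes from both
sides. It follows that a finite complex with an almost free action
of a torus of rank $r\ge 4$ has total rational Betti number at
least $6r-8$. For $r=4$ this is Halperin's toral rank conjecture,
which was known for $r\le 3$.
\end{abstract}

\section{Introduction}

Let a torus $T$ of rank $r$ act almost freely, that is with finite
isotropy groups, on a nonempty finite $T$-CW complex $X$. How small
can the total Betti number $\beta(X)=\dim H^*(X;\QQ)$ be? A product
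of $r$ spheres of odd dimension has $\beta(X)=2^r$, and the
{\it toral rank conjecture} of Halperin [Ha] asserts that no
smaller value occurs.

The conjecture is known for $r\le 3$. This follows from the
estimates $\beta(X)\ge 2r$ and, for $r\ge 3$, $\beta(X)\ge 2(r+1)$
(see [AP] and [P]). The best general estimate we know of is
$\beta(X)\ge 2(r+\lfloor r/3\rfloor)$, due to Amann [A]. In the
first open case $r=4$ it yields $10$, where $16$ is expected.
Further results need additional hypotheses, such as formality
conditions ([U], [AZ]) or conditions on $X$ like being
cohomologically symplectic ([Z]).

We shall prove the conjecture for $r=4$ without any additional
hypothesis. More generally we show that
$$\beta(X)\ge 6r-8\qquad\text{for all } r\ge 4$$
(Theorem \ref{Toral}). For $r\ge 5$ this improves the estimates
just quoted, but it is smaller than $2^r$, and we do not settle the
conjecture there.

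As usual the problem is translated into one about free differential
graded modules over $H^*(BT;\QQ)$, and our main result is the
corresponding algebraic statement (Theorem \ref{Main}). An algebraic
form of the conjecture, for differential modules with a free flag,
was proposed by Avramov, Buchweitz and Iyengar [ABI], who obtained
it in dimension at most $3$. Walker [W] proved the bound $2^r$ for
free resolutions over regular rings of characteristic $\ne 2$. For
differential graded modules, however, it fails when $r\ge 8$, as
Iyengar and Walker [IW] have shown. An account of these matters is
given in [BG].

Our tool is the Koszul bicomplex of a short complex, studied by Ichim
and Vetter [IV] in continuation of work of Bruns and Vetter [BV]. We
need it with the roles of the exterior and the symmetric powers
interchanged. From [IV] we also take the way it is used: a class at
the end of the bicomplex, which visibly does not vanish, is
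transported into an exterior power of a module whose rank is to be
bounded (Theorem \ref{Detection}). Kumar, Peterson and Rao [KPR]
argue in a similar way with monads, and the study of syzygies as
vector bundles with prescribed cohomology goes back to Horrocks [Ho].

The mere existence of such classes is not enough for our purpose. The
additional step is to keep track of the twist in which a class
lives. By Serre duality this twist bounds a first Chern class
(Theorem \ref{Estimate}). The dual module bounds the same Chern class
from the other side, and the two bounds are compatible only if the
ranks are large.

\section{Preliminaries}\label{Preliminaries}

Throughout, $k$ is a field of characteristic $0$,
$S=k[x_0,\ldots,x_n]$ with $n\ge 3$, $\mm=(x_0,\ldots,x_n)$, and
$\PP=\PP^n_k$. A {\it bundle} is a locally free sheaf $\cV$ of finite
rank on $\PP$. We denote its dual by $\cV^\vee$, its first Chern
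class by $\deg\cV\in\mathbb Z$, and we set
$H^q_*(\cV)=\bigoplus_\tau H^q(\PP,\cV(\tau))$. Hypercohomology is
written $\HH^q$ and $\HH^q_*$.

A bundle is {\it split} if it is a direct sum of line bundles. A
split bundle has $H^q_*=0$ for $0<q<n$, and $H^n(\cO(\tau))\ne 0$ if
and only if $\tau\le -n-1$. A map of split bundles is {\it minimal}
if the entries of a representing matrix lie in $\mm$.

We record two standard facts. The second is the usual device for
bounding regularity by means of a complex (see [GLP]).

\begin{proposition}\label{Sections}
Let $\cC$ be a bounded complex of split bundles with $\cC^p=0$ for
$p<0$. Then the natural map $H^q\big(H^0_*(\cC)\big)\to\HH^q_*(\cC)$
is injective for $q\le n$.
\end{proposition}

\begin{proof}
The spectral sequence $E_1^{p,i}=H^i_*(\cC^p)\Rightarrow
\HH^{p+i}_*(\cC)$ is concentrated in the rows $i=0$ and $i=n$. So the
only higher differential ending in position $(q,0)$ starts in
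position $(q-n-1,n)$, and there is nothing in this position if
$q\le n$.
\end{proof}

\begin{proposition}\label{Chase}
Let $\cdots\to\cC_1\to\cC_0\to\cW\to 0$ be an exact sequence with
split bundles $\cC_i$, and let $0<q<n$. If $H^{n-q}(\cW)\ne 0$, then
$H^n(\cC_q)\ne 0$.
\end{proposition}

\begin{proof}
Set $\cW_0=\cW$ and $\cW_{i+1}=\Ker(\cC_i\to\cW_i)$. The connecting
maps
$$H^{n-q}(\cW_0)\to H^{n-q+1}(\cW_1)\to\cdots\to H^n(\cW_q)$$
are injective, and $H^n(\cW_q)$ is a quotient of $H^n(\cC_q)$.
\end{proof}

\section{Koszul Bicomplexes}\label{Bicomplexes}

By a {\it short complex} we mean a complex of bundles
$$\cP:\qquad \cA\overset{\phi}\longrightarrow\cG
\overset{\psi}\longrightarrow\cF,$$
placed in the cohomological degrees $0,1,2$. We regard
$$\cK(\cP)=\ext\cA\otimes S(\cG)\otimes\ext\cF$$
as the free supercommutative $\cO$-algebra on the odd generators
$\cA$, $\cF$ and the even generators $\cG$. Let $d_\phi$ be the odd
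derivation which is $\phi$ on $\cA$ and zero on $\cG$ and $\cF$, and
let $\partial_\psi$ be the odd derivation which is $\psi$ on $\cG$
and zero on $\cA$ and $\cF$. Then $d_\phi^2$, $\partial_\psi^2$ and
$d_\phi\partial_\psi+\partial_\psi d_\phi$ are derivations which
vanish on the generators, the last one because $\psi\phi=0$. So they
are zero, and $\cK(\cP)$ decomposes into the {\it Koszul bicomplexes}
$$
\begin{CD}
\ext^j\cA@>d_\phi>>\ext^{j-1}\cA\otimes\cG@>d_\phi>>
\ext^{j-2}\cA\otimes S_2(\cG)@>>>\cdots\\
@. @V\partial_\psi VV @V\partial_\psi VV\\
@. \ext^{j-1}\cA\otimes\cF@>d_\phi>>
\ext^{j-2}\cA\otimes\cG\otimes\cF@>>>\cdots\\
@. @. @V\partial_\psi VV\\
@. @. \ext^{j-2}\cA\otimes\ext^2\cF@>>>\cdots
\end{CD}
$$
We denote the total complex of this bicomplex by $\cK_j(\cP)$. It is
the direct sum of the bundles
$\ext^u\cA\otimes S_e(\cG)\otimes\ext^w\cF$ with $u+e+w=j$, such a
summand having degree $e+2w$. The construction is functorial in
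$\cP$.

We say that $\cP$ {\it resolves} the bundle $\cE$ if there is an
exact sequence $0\to\cE\to\cA\to\cG\to\cF\to 0$.

\begin{proposition}\label{Resolution}
If $\cP$ resolves $\cE$, then the inclusion $\ext^j\cE\to\cK_j(\cP)$
is a quasi-isomorphism.
\end{proposition}

\begin{proof}
The assertion is local. Locally $\cP$ is the direct sum of $\cE$ and
of complexes $\cO\overset{1}\to\cO$, and $\cK$ turns direct sums into
tensor products. For a complex $\cO\overset{1}\to\cO$ in the degrees
$0,1$ we obtain the Koszul complex of one polynomial variable, and
for one in the degrees $1,2$ the de Rham complex of one polynomial
variable. Since $k$ has characteristic $0$, each of these is the
direct sum of $\cO$, in weight $j=0$, and a contractible complex.
\end{proof}

A bundle can therefore inherit cohomology from a second short
complex, which need not be exact.

\begin{theorem}\label{Detection}
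Let
$$
\begin{CD}
\tilde\cP:\quad@.\tilde\cA@>>>\tilde\cG@>>>\cF\\
@. @VVV @VVV @|\\
\cP:\quad@.\cA@>\phi>>\cG@>\psi>>\cF
\end{CD}
$$
be a morphism of short complexes. Suppose that $\tilde\cP$ resolves
$\cE$, that $\cA$, $\cG$ and $\cF=\bigoplus_{i=1}^b\cO(-a_i)$ are
split $(b\ge 0)$, and that $\phi$ and $\psi$ are minimal. Suppose
furthermore that some $g\in H^0(\tilde\cG(a))$ is mapped to an element
of a homogeneous basis of $H^0_*(\cG)$. Let $j\ge 1$, and set
$$w=\min(j,b),\qquad \tau=(j-w)a+a_1+\cdots+a_w.$$
If $j+w\le n$, then $H^{j+w}\big((\ext^j\cE)(\tau)\big)\ne 0$.
\end{theorem}

\begin{proof}
Set $q=j+w$. The summand of $\cK_j(\tilde\cP)$ with exponents
$u',e',w'$ has degree $j-u'+w'\le q$. Let $f_i\in H^0(\cF(a_i))$,
$i=1,\ldots,b$, be the canonical basis of $H^0_*(\cF)$. Then
$$\sigma=g^{j-w}\otimes f_1\wedge\ldots\wedge f_w$$
is a global section of $\cK_j(\tilde\cP)(\tau)$ in the top degree $q$.
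So it is a cocycle, and by Proposition \ref{Resolution} it defines a
class in
$$\HH^q\big(\cK_j(\tilde\cP)(\tau)\big)\iso
H^q\big((\ext^j\cE)(\tau)\big).$$

The complex $\cK_j(\cP)$ consists of split bundles, and its maps are
minimal. The image of $\sigma$ belongs to a basis of the free
$S$-module $H^0_*(\cK_j(\cP)^q)$. Hence it is not a coboundary in
$H^0_*(\cK_j(\cP))$, and by Proposition \ref{Sections} its class in
$\HH^q_*(\cK_j(\cP))$ is not zero. This class is the image of the
class of $\sigma$.
\end{proof}

\section{Degree Sensitivity}\label{Degree}

We now give the variables $x_i$ the degree $2$. A {\it DG module} is a
graded $S$-module $D=\bigoplus_pD^p$ with an $S$-linear map
$d:D\to D$ of degree $1$ such that $d^2=0$. It is {\it minimal} if
$d(D)\subset\mm D$.

In this section {\it $D$ is a minimal DG module which is finitely
generated and free over $S$, and $0<\dim_kH(D)<\infty$. We fix a
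homogeneous basis of $D$ and assume that the least degree of a basis
element is $0$. We denote the greatest degree by $t$ and set
$s=t+1$.}
\smallskip

For every integer $p$ we regard $\bigoplus_iD^{p+2i}$ as a module over
the standard graded polynomial ring, with $i$th component $D^{p+2i}$.
Let $\cD_p$ be the associated sheaf on $\PP$. Then
\begin{equation}\label{Split}
\cD_p=\bigoplus_y\cO\Big(\frac{p-\deg y}2\Big),
\end{equation}
where $y$ runs through the basis elements with $\deg y\equiv p\ (2)$.
We have $H^0(\cD_p)=D^p$ and $\cD_{p+2}=\cD_p(1)$. The differential
induces a complex
\begin{equation}\label{Unrolled}
\cdots\to\cD_{p-1}\overset d\to\cD_p\overset d\to\cD_{p+1}\to\cdots
\end{equation}
with minimal maps, and this complex is exact because $H(D)$ has finite
dimension. Set
$$\cZ_p=\Ker(\cD_p\to\cD_{p+1}),\qquad z_p=\rank\cZ_p.$$
Being an $n$th syzygy on $\PP$, the sheaf $\cZ_p$ is a bundle. In
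particular (\ref{Unrolled}) is locally split. Since
$\cZ_{p+2}=\cZ_p(1)$, the number $z_p$ depends only on the parity of
$p$, and the exact sequences $0\to\cZ_p\to\cD_p\to\cZ_{p+1}\to 0$ give
\begin{equation}\label{Rank}
\rank D=2(z_0+z_1).
\end{equation}

It is convenient to normalize the first Chern class as follows. For
a bundle $\cV$ we set
$$\delta_p(\cV)=(s-p)\rank\cV+2\deg\cV,\qquad\text{and}\qquad
\delta_p=\delta_p(\cZ_p).$$
The function $\delta_p(\,\cdot\,)$ is additive, and it takes the value
$s-\deg y$ on the summand of (\ref{Split}) which belongs to $y$.
Furthermore $\delta_{p+2}(\cV(1))=\delta_p(\cV)$, so $\delta_p$ too
depends only on the parity of $p$.

Let $D'=\Hom_S(D,S)$, equipped with the transposed differential and
graded in such a way that the basis element dual to $y$ has degree
$t-\deg y$. The objects attached to $D'$ will be marked by a prime.

\begin{proposition}\label{Duality}
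The DG module $D'$ satisfies the general assumption of this section,
with the same number $s$. For all $p$ we have
$$z'_{s-p}=z_p\qquad\text{and}\qquad \delta_p+\delta'_{s-p}=s\,z_p.$$
\end{proposition}

\begin{proof}
Clearly $D'$ is minimal, and its basis elements have least degree $0$
and greatest degree $t$. By (\ref{Split}) we have
$\cD'_p=\cD_{t-p}^\vee$, and the complex formed by these bundles is
the dual of (\ref{Unrolled}). It is therefore exact, and the finitely
generated module $H(D')$ has finite dimension. By minimality a basis
element of degree $0$ is a cocycle but not a coboundary, so
$H(D')\ne 0$. Finally
$$\cZ'_{s-p}=\Ker\big(\cD_{p-1}^\vee\to\cD_{p-2}^\vee\big)
=(\cD_{p-1}/\cZ_{p-1})^\vee=\cZ_p^\vee,$$
whence $z'_{s-p}=z_p$ and $\delta'_{s-p}=p\,z_p-2\deg\cZ_p$.
\end{proof}

The next result says that cohomology of an exterior power in a low
twist forces the first Chern class to be large.

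\begin{theorem}\label{Estimate}
Let $\cV$ be a direct summand of $\cZ_p$. Suppose that
$H^q\big((\ext^j\cV)(\tau)\big)\ne 0$ for some $j\ge 1$ and $0<q<n$.
Then
$$\delta_p(\cV)\ge j(s-p)-q-2\tau.$$
\end{theorem}

\begin{proof}
Set $c=\deg\cV$ and $h=\rank\cV-j$. Since $\ext^j\cV$ is neither zero
nor a line bundle, we have $h\ge 1$. There is an isomorphism
$(\ext^j\cV)^\vee\iso(\ext^h\cV)(-c)$, so Serre duality yields
$$H^{n-q}\big((\ext^h\cV)(-c-\tau-n-1)\big)\ne 0.$$
In characteristic $0$ the bundle $\ext^h\cV$ is a direct summand of
$\cZ_p^{\otimes h}$. Consequently
$H^{n-q}\big(\cZ_p^{\otimes h}(-c-\tau-n-1)\big)\ne 0$.

The $h$th tensor power of the locally split resolution
$\cdots\to\cD_{p-2}\to\cD_{p-1}$ of $\cZ_p$ is a resolution of
$\cZ_p^{\otimes h}$ by split bundles. Its $q$th term is
$$\cC_q=\bigoplus_{i_1+\cdots+i_h=q}
\cD_{p-1-i_1}\otimes\cdots\otimes\cD_{p-1-i_h}.$$
By Proposition \ref{Chase} we have $H^n(\cC_q(-c-\tau-n-1))\ne 0$.
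This means that one of the line bundles $\cO(m)$ into which $\cC_q$
decomposes has $m\le c+\tau$. On the other hand, by (\ref{Split}) each
of the line bundles $\cO(m')$ in $\cD_{p-1-i}$ satisfies
$2m'\ge p-1-i-t=p-s-i$. Therefore
$$2c+2\tau\ge 2m\ge h(p-s)-q.$$
Adding $(s-p)\rank\cV=(s-p)(h+j)$, we get the assertion.
\end{proof}

We apply this to the classes which the Koszul bicomplexes produce
from the basis elements of lowest degree.

\begin{theorem}\label{Fundamental}
We have $z_1>0$, and the following inequalities hold:
\begin{enumerate}
\item[\rm(a)] $\delta_1\ge (n-1)\,s$;
\item[\rm(b)] $\delta_0\ge\Big(2+\dfrac{(n-1)(n-3)}{z_1}\Big)\,s$.
\end{enumerate}
\end{theorem}

\begin{proof}
There are basis elements of odd degree, since otherwise $d=0$ and
$H(D)=D$ would have infinite dimension. Let $v$ be one of least odd
degree, and write $\alpha=\deg v=2a-1$. Then $1\le\alpha<s$. Let
$y_1,\ldots,y_b$ be the basis elements of degree $<\alpha$, numbered
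so that $\deg y_1=0$. They have even degrees $2a_1,\ldots,2a_b$. Since
$d(D)\subset\mm D$, comparison of degrees shows that
\begin{equation}\label{Low}
dy_1=\cdots=dy_b=0\qquad\text{and}\qquad dv\in Sy_1+\cdots+Sy_b.
\end{equation}

(a) The cocycle $y_1$ spans a direct summand $\cO$ of $\cD_0$ which is
contained in $\cZ_0$. Let $\tilde\cA\subset\cD_{-1}$ be its preimage
under $d$. It is an extension of $\cO$ by $\cZ_{-1}$, so the short
complex $\tilde\cP:\tilde\cA\to\cO\to 0$ resolves $\cZ_{-1}$. It is a
subcomplex of $\cP:\cD_{-1}\to\cO\to 0$, where the first map is $d$
followed by the projection $\cD_0\to\cO$. This map is minimal. We
apply Theorem \ref{Detection} with $\cF=0$, $g=y_1$ and $j=n-1$, and
obtain
$$H^{n-1}\big(\ext^{n-1}\cZ_{-1}\big)\ne 0.$$
In particular $z_1>0$. Theorem \ref{Estimate}, with $p=-1$, $q=n-1$
and $\tau=0$, gives
$$\delta_1=\delta_{-1}\ge(n-1)(s+1)-(n-1)=(n-1)s.$$

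(b) Write $\cD_0=\cF\oplus\cA(1)$, where
$\cF=\bigoplus_{i=1}^b\cO(-a_i)$ is spanned by $y_1,\ldots,y_b$ and
$\cA(1)$ by the other basis elements of even degree. By (\ref{Low}) we
have $\cF\subset\cZ_0$. Hence
\begin{equation}\label{Summand}
\cZ_{-2}=\cF(-1)\oplus\cE\qquad\text{with}\qquad
\cE=\cZ_{-2}\cap\cA,
\end{equation}
and $d$ maps $\cA\subset\cD_{-2}$ onto $\cZ_{-1}$ with kernel $\cE$.
Let $\tilde\cG\subset\cD_{-1}$ be the preimage of $\cF$ under $d$. It
is an extension of $\cF$ by $\cZ_{-1}$, and the short complex
$$\tilde\cP:\qquad\cA\to\tilde\cG\to\cF$$
resolves $\cE$. It is a subcomplex of
$$\cP:\qquad\cA\to\cD_{-1}\to\cF,$$
where the second map is $d$ followed by the projection $\cD_0\to\cF$.
Both maps of $\cP$ are minimal. The basis element
$v\in H^0(\cD_{-1}(a))$ lies in $H^0(\tilde\cG(a))$ by (\ref{Low}).

We choose
$$j=\max\Big(n-1-b,\ \Big\lfloor\frac{n-1}2\Big\rfloor\Big),
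\qquad w=\min(j,b),\qquad q=j+w.$$
Since $n\ge 3$ and $b\ge 1$, we have $j\ge w\ge 1$. Furthermore
$j+b\ge n-1$, and $q\le n-1$ because $q\le j+b$ and $q\le 2j$.
Theorem \ref{Detection}, with $g=v$, shows that
$H^q\big((\ext^j\cE)(\tau)\big)\ne 0$ where
$$2\tau=(j-w)(\alpha+1)+\sum_{i=1}^w\deg y_i.$$
From Theorem \ref{Estimate}, with $p=-2$, we get
$$\delta_{-2}(\cE)\ge j(s+2)-(j+w)-2\tau
=(j-w)(s-\alpha)+\sum_{i=1}^w(s-\deg y_i).$$
In view of (\ref{Summand}) it follows that
$$\delta_0=\delta_{-2}\ge (j-w)(s-\alpha)+\sum_{i=1}^w(s-\deg y_i)
+\sum_{i=1}^b(s-\deg y_i).$$
The right hand side is a sum of $j+b\ge n-1$ terms, each of which is
at least $s-\alpha>0$. The two terms with $i=1$ are equal to $s$.
Thus
\begin{equation}\label{Even}
\delta_0\ge 2s+(n-3)(s-\alpha).
\end{equation}

It remains to eliminate $\alpha$. The line bundles in the
decomposition (\ref{Split}) of $\cD_1$ have degree at most
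$(1-\alpha)/2$. Since $\ext^{z_1}\cZ_1$ is a line bundle contained in
$\ext^{z_1}\cD_1$, we have $2\deg\cZ_1\le z_1(1-\alpha)$, that is
$\delta_1\le z_1(s-\alpha)$. Together with (a) this yields
$s-\alpha\ge(n-1)s/z_1$, and (b) follows from (\ref{Even}).
\end{proof}

\section{Almost free torus actions}

We combine Theorem \ref{Fundamental} for a DG module with the same
theorem for its dual.

\begin{theorem}\label{Main}
Let $S$ be a polynomial ring in $r\ge 4$ variables of degree $2$ over
a field $k$ of characteristic $0$. Let $D$ be a DG module which is
finitely generated and free over $S$, and suppose that
$0<\dim_kH(D)<\infty$. Then
$$\rank D\ge 6r-8.$$
In particular $\rank D\ge 2^4$ if $r=4$.
\end{theorem}

\begin{proof}
Suppose that $dy\notin\mm D$ for some homogeneous element $y$. Then
$y$ and $dy$ are part of a homogeneous basis and span an acyclic DG
submodule. The quotient is free of smaller rank and has the same
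cohomology. So we may assume $D$ to be minimal. After a shift of the
grading we are in the situation of section \ref{Degree}, with
$n=r-1\ge 3$. Set $\rho=z_0+z_1$ and $\kappa=(n-1)(n-3)$. By
(\ref{Rank}) we have to show that $\rho\ge 3n-1$.

First let $s$ be even. Then Proposition \ref{Duality} reads
$$z'_1=z_1,\qquad s\,z_1=\delta_1+\delta'_1,\qquad
s\,z_0=\delta_0+\delta'_0,$$
and Theorem \ref{Fundamental}, applied to $D$ and $D'$, gives
$$z_1\ge 2(n-1),\qquad z_0\ge 4+\frac{2\kappa}{z_1}.$$
The function $z\mapsto z+2\kappa/z$ is increasing for $z\ge 2(n-1)$,
since there $z^2\ge 2\kappa$. Hence
$$\rho\ge 4+2(n-1)+(n-3)=3n-1.$$

Now let $s$ be odd. Then
$$z'_1=z_0,\qquad s\,z_0=\delta_0+\delta'_1,\qquad
s\,z_1=\delta_1+\delta'_0,$$
and Theorem \ref{Fundamental} gives
$$z_0\ge n+1+\frac{\kappa}{z_1},\qquad
z_1\ge n+1+\frac{\kappa}{z_0}.$$
Since $1/z_0+1/z_1\ge 4/\rho$, we obtain
$\rho\ge 2n+2+4\kappa/\rho$. If $\rho\le 4(n-1)$, the right hand side
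is at least $2n+2+(n-3)=3n-1$. Otherwise $\rho>4(n-1)\ge 3n-1$.
\end{proof}

For the passage to topology we use the minimal Hirsch--Brown model
(see [AP], 3.5 and Appendix B, or [P]). Let $T$ be a torus of rank $r$
and $X$ a finite $T$-CW complex, for example a compact smooth
$T$-manifold. The ring $S=H^*(BT;\QQ)$ is a polynomial ring in $r$
variables of degree $2$, and the free graded module
$S\otimes_\QQ H^*(X;\QQ)$ carries an $S$-linear differential of degree
$1$ whose cohomology is the equivariant cohomology $H^*_T(X;\QQ)$. If
the action is almost free, then $H^*_T(X;\QQ)\iso H^*(X/T;\QQ)$.

\begin{theorem}\label{Toral}
Let a torus $T$ of rank $r\ge 4$ act almost freely on a nonempty
finite $T$-CW complex $X$. Then
$$\dim H^*(X;\QQ)\ge 6r-8.$$
In particular the toral rank conjecture holds for tori of rank $4$.
\end{theorem}

\begin{proof}
The minimal Hirsch--Brown model is free of rank $\dim H^*(X;\QQ)$. Its
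cohomology $H^*(X/T;\QQ)$ is nonzero and has finite dimension. So
Theorem \ref{Main} applies.
\end{proof}

\begin{corollary}
Let a torus $T$ act on a nonempty finite $T$-CW complex $X$, and
suppose that all orbits have dimension at least $c$, where $c\ge 4$.
Then $\dim H^*(X;\QQ)\ge 6c-8$.
\end{corollary}

\begin{proof}
Only finitely many isotropy Lie algebras occur, and each of them has
codimension at least $c$ in the Lie algebra of $T$. A general rational
subspace of dimension $c$ meets all of them in $0$. The corresponding
subtorus acts almost freely. The proof of Theorem \ref{Toral} applies
to it, because its orbit space has finite-dimensional rational
cohomology.
\end{proof}

\begin{remarks}
(a) For $r=4$ both inequalities of Theorem \ref{Fundamental} are
sharp. Let $D$ be the Koszul complex of $x_0,\ldots,x_3$, which is the
model of $T$ acting on itself. Then $s=5$,
$\cZ_0=\cO\oplus\Omega^2_\PP(1)$ and
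$\cZ_1=\Omega^1_\PP(1)\oplus\cO(-2)$, so that
$\delta_0=\delta_1=10=2s$.

\noindent(b) Theorem \ref{Main} remains true if the variables have
arbitrary positive even degrees $2w_i$. The substitution
$x_i\mapsto x_i^{w_i}$ is a finite flat base change to the case
treated above. It preserves the rank and the hypothesis on $H(D)$.

\noindent(c) The $\mathbb Z$-grading cannot be replaced by a
$\mathbb Z/2$-grading. Let $\cN$ be a null correlation bundle on
$\PP^3$. The five sections of $\cN(1)$ map its projectivization onto a
three-dimensional quadric, so four general ones generate $\cN(1)$. We
get an exact sequence $0\to\cE\to\cO^4\to\cN(1)\to 0$ with
$\rank\cE=2$. Bundles of rank $2$ are self-dual up to a twist. Hence
this sequence and its dual can be spliced to a periodic complex, given
by two $4\times 4$ matrices of quadrics. This is a free
$\mathbb Z/2$-graded differential module of rank $8$ over a polynomial
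ring in four variables, and its homology is nonzero and has finite
dimension.

\noindent(d) We have not used the multiplicative structure of
$H^*_T(X;\QQ)$. By [IW], an argument which ignores it cannot give the
bound $2^r$ for $r\ge 8$. We do not know whether $\rank D\ge 2^r$
holds in Theorem \ref{Main} for $r=5,6,7$.
\end{remarks}

\begin{thebibliography}{KPR}

\bibitem[A]{A} M. Amann. {\em Cohomological consequences of (almost)
free torus actions}. Preprint, arXiv:1204.6276.

\bibitem[ABI]{ABI} L.L. Avramov, R.-O. Buchweitz, and S. Iyengar.
{\em Class and rank of differential modules}. Invent. Math. {\bf 169}
(2007), 1--35.

\bibitem[AP]{AP} C. Allday and V. Puppe. {\em Cohomological Methods in
Transformation Groups}. Cambridge Stud. Adv. Math. {\bf 32}, Cambridge
Univ. Press 1993.

\bibitem[AZ]{AZ} M. Amann and L. Zoller. {\em The toral rank conjecture
and variants of equivariant formality}. J. Math. Pures Appl.
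{\bf 173} (2023), 43--95.

\bibitem[BG]{BG} A. Boocher and E. Grifo. {\em Lower bounds on Betti
numbers}. arXiv:2108.05871.

\bibitem[BV]{BV} W. Bruns and U. Vetter. {\em The Koszul complex in
projective dimension one}. Geometric and Combinatorial Aspects of
Commutative Algebra, Marcel Dekker 2001, 89--98.

\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld, and C. Peskine. {\em On a
theorem of Castelnuovo, and the equations defining space curves}.
Invent. Math. {\bf 72} (1983), 491--506.

\bibitem[Ha]{Ha} S. Halperin. {\em Rational homotopy and torus
actions}. Aspects of Topology, London Math. Soc. Lecture Note Ser.
{\bf 93}, Cambridge Univ. Press 1985, 293--306.

\bibitem[Ho]{Ho} G. Horrocks. {\em Vector bundles on the punctured
spectrum of a local ring}. Proc. London Math. Soc. (3) {\bf 14}
(1964), 689--713.

\bibitem[IV]{IV} B. Ichim and U. Vetter. {\em Koszul bicomplexes and
generalized Koszul complexes in projective dimension one}. arXiv,
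October 2005.

\bibitem[IW]{IW} S.B. Iyengar and M.E. Walker. {\em Examples of finite
free complexes of small rank and small homology}. Acta Math.
{\bf 221} (2018), 143--158.

\bibitem[KPR]{KPR} N. Mohan Kumar, C. Peterson, and A.P. Rao.
{\em Monads on projective spaces}. Manuscripta Math. {\bf 112} (2003),
183--189.

\bibitem[P]{P} V. Puppe. {\em Multiplicative aspects of the
Halperin--Carlsson conjecture}. Georgian Math. J. {\bf 16} (2009),
369--379.

\bibitem[U]{U} Yu. Ustinovskiy. {\em On almost free torus actions and
Horrocks conjecture}. Preprint, arXiv, 2012.

\bibitem[W]{W} M.E. Walker. {\em Total Betti numbers of modules of
finite projective dimension}. Ann. of Math. (2) {\bf 186} (2017),
641--646.

\bibitem[Z]{Z} L. Zoller. {\em New bounds on the toral rank with
application to cohomologically symplectic spaces}. Transform. Groups
{\bf 25} (2020), 625--644.

\end{thebibliography}
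\end{document}
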